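\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb,fullpage,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{defi}[theorem]{Definition}
\newtheorem{rem}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\Perf}{\mathsf{Perf}}
\newcommand{\Ab}{\mathsf{Ab}}
\newcommand{\kk}{\mathbf{k}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\qq}{\mathfrak{q}}
\DeclareMathOperator{\cone}{cone}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\im}{im}
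\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Spec}{Spec}

\begin{document}
\begin{abstract}
Let $A$ be a differential graded algebra over a field. We prove that every rank function on $\Perf(A)$ is induced by a map from $A$ to a differential graded algebra with von Neumann regular homology. Every nonzero integral rank function is induced by a map to a simple Artinian one, unique up to a common extension. Over an arbitrary commutative ring we determine exactly which rank functions arise in these two ways. This extends the classification of Chuang and Lazarev beyond localizing rank functions and answers their question on functors to simple triangulated categories. As an application, every Sylvester rank function on an algebra over a field comes from a von Neumann regular ring. The main tool is a theorem on gluing rank functions along a semiorthogonal decomposition.
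\end{abstract}
\title{Realization of rank functions on triangulated categories}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\section{Introduction}
A homomorphism from a ring $R$ to a simple Artinian ring assigns a rank to every matrix over $R$. By the work of Cohn, Malcolmson and Schofield \cite{Cohn,Mal,Sch}, this construction can be reversed. A Sylvester rank function on $R$ with values in $\frac1n\Z$ comes from such a homomorphism provided that every integer, viewed in $R$, has rank $0$ or $1$. The homomorphism is unique up to passing to a common extension of the targets \cite[Chapter 7]{Sch}.

Chuang and Lazarev \cite{CL} defined rank functions on triangulated categories and proved a derived counterpart of a part of this theory. For a differential graded (dg) algebra $A$, they match the \emph{localizing} prime rank functions on $\Perf(A)$ with the finite homological epimorphisms from $A$ to simple Artinian dg algebras \cite[Theorems 6.4 and 6.5]{CL}. Being localizing means that each morphism of rank zero factors through an object of rank zero, and this can fail even for the rank defined by a one-dimensional representation of a finite-dimensional algebra. They ask how far general functors to simple triangulated categories are determined by rank functions. They also suggest in \cite[Remark 6.3]{CL} that real-valued rank functions should be related to dg versions of von Neumann regular rings.

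The closest subsequent work is that of Conde, Gorsky, Marks and Zvonareva \cite{CGMZ}. They identify rank functions with additive functions on the abelianization and, following Crawley-Boevey \cite{CB}, describe the integral ones by endofinite objects. They also extend the bijection of \cite{CL} to basic rank functions whose morphisms of rank zero form an idempotent ideal, the targets being homological epimorphisms $A\to B$ with $\Perf(B)$ locally finite \cite[Theorem F]{CGMZ}.

Here we impose no condition on the ideal of morphisms of rank zero. Suppose first that $A$ is a dg algebra over a field. We show that \emph{every} rank function on $\Perf(A)$ is induced by a map $A\to B$, where $H(B)$ is graded von Neumann regular (Theorem \ref{thm:regular}). We show further that maps from $A$ to simple Artinian dg algebras, taken up to common extension, are in bijection with the rank functions $\rho$ that have bounded denominators and satisfy $\rho(A)=1$ (Theorem \ref{thm:simple}). The integral ones correspond to dg skew-fields.

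Over a general commutative ring $\kk$ there is an obstruction, and the same two theorems identify it. A rank function comes from a regular dg algebra if and only if it is \emph{reduced}, which means that it annihilates the action of the tensor-nilpotent maps of perfect $\kk$-complexes. For $\kk=\Z$ this says that $p\cdot\id_X$ and $p^2\cdot\id_X$ have the same rank for all primes $p$ and all objects $X$. Unlike the classical condition on integers, it can fail for an integral rank function with $\rho(A)=1$. We also treat triangulated categories with no enhancement (Theorem \ref{thm:triangulated}), which answers the question of \cite{CL} in the form in which it was asked.

These results have a consequence for ordinary rings. A Sylvester rank function is called \emph{regular} if it is pulled back from a von Neumann regular ring. Whether all Sylvester rank functions on algebras over a field are regular is a question arising from \cite[Chapter 7]{Sch}; see \cite[Section 5]{Jai}. To our knowledge it was open. The answer was known to be positive for limits of rank functions with bounded denominators and for particular algebras, see e.g.\ \cite{AC,JL}. We prove that it is always positive. More precisely, a Sylvester rank function on an arbitrary ring is regular if and only if $\rk(p)=\rk(p^2)$ for all primes $p$ (Theorem \ref{thm:sylvester}).

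All of this rests on one construction. Rank functions on the two components of a semiorthogonal decomposition extend to the whole category, by a formula modelled on the description of the inner rank of a linear matrix through shrunk subspaces \cite{Cohn,FR}. We join two categories along a bimodule and then invert the elements of the bimodule that have full rank. Relations holding in the bimodule then become relations between morphisms. For rings, the device of inverting an element in the corner of a triangular matrix ring goes back to Schofield \cite{Sch}, see also \cite{She}. The Cohn--Schofield theorem itself is not used.

Section \ref{s:gluing} contains the gluing theorem and an amalgamation theorem. Section \ref{s:reduced} deals with reduced rank functions; over a field its results are trivial. Regular targets are constructed in Section \ref{s:regular} and simple ones in Section \ref{s:simple}, and Section \ref{s:triangulated} dispenses with enhancements.

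\subsection{Notation and conventions}
We fix a nonzero commutative ring $\kk$ and write $\kappa(\pp)$ for its residue field at a prime $\pp$. Complexes are graded homologically, tensor products are derived, and dg algebras and dg categories are $\kk$-linear. Categories carrying rank functions are essentially small.

A \emph{rank function} on a triangulated category is a function $\rho\geq0$ on objects which is invariant under $\Sigma$, additive on direct sums, and satisfies $\rho(Y)\leq\rho(X)+\rho(Z)$ for each exact triangle $X\to Y\to Z\rightsquigarrow$. The rank of a morphism $f:X\to Y$ is defined by
\begin{equation}\label{eq:cone}
\rho(\cone f)=\rho(X)+\rho(Y)-2\rho(f).
\end{equation}
We call $\rho$ \emph{integral} if all morphisms have integer rank, and \emph{object-faithful} (\emph{morphism-faithful}) if nonzero objects (morphisms) have nonzero rank. The $d$-periodic refinements of \cite{CL} with $d>1$ are not considered.

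Objects, morphisms and rank functions of a pretriangulated dg category $\C$ are those of $H_0(\C)$, and $\C(X,Y)$ is the complex of morphisms. A \emph{ranked category} is a pretriangulated dg category with a rank function. A \emph{functor} between dg categories is a quasi-functor. We use pretriangulated hulls, dg quotients and cofibrant replacements as in \cite{Dri,Kel,Toe}. In particular, a cofibrant dg category has cofibrant morphism complexes, and a functor out of it is represented by a dg functor.

Maps of dg algebras are taken in the homotopy category. Maps $A\to B$ correspond, compatibly with composition, to isomorphism classes of pairs consisting of a functor $\Phi:\Perf(A)\to\Perf(B)$ and an isomorphism $\Phi(A)\cong B$; see \cite[Section 4.8.5]{Lur}. As in \cite{CL}, a dg algebra is a \emph{dg skew-field} if its homology is a graded skew-field, and is \emph{simple Artinian} if its homology is a graded matrix algebra over one. Every perfect module over a dg skew-field $K$ is a finite sum of shifts of $K$. The number of summands is an integral rank function, denoted by $\dim$.

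\section{Gluing of rank functions}\label{s:gluing}
For a triangulated category $\T$, let $\Ab(\T)$ be the abelian category of finitely presented functors from $\T^{op}$ to abelian groups. It contains $\T$ as the representable functors, and exact functors of triangulated categories extend to exact functors of these abelian categories. Every object of $\Ab(\T)$ is the image of a morphism of $\T$. Every subobject of $X\in\T$ can be written both as $\im g$ and as $\ker e$, for morphisms $g:W\to X$ and $e:X\to V$ of $\T$.

By \cite[Theorem A]{CGMZ}, rank functions on $\T$ correspond to the nonnegative $\Sigma$-invariant functions on $\Ab(\T)$ that are additive on short exact sequences, via $\rho(f)=\rho(\im f)$. In particular, for $g$ and $e$ as above,
\begin{equation}\label{eq:nullity}
\rho(eg)=0\quad\Longrightarrow\quad\rho(g)+\rho(e)\leq\rho(X).
\end{equation}
We write $\A_\rho$ for the Serre quotient of $\Ab(\T)$ by the objects of rank zero. Recall also that $\rho$ descends to an object-faithful rank function on the Verdier quotient of $\T$ by the subcategory $\Ker\rho$ of objects of rank zero, and that it extends uniquely to the idempotent completion of $\T$ \cite[Corollary 4.4 and Lemma 4.10]{CL}.

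\subsection{Semiorthogonal decompositions}
\begin{theorem}\label{thm:gluing}
Let $\T$ be generated, as a triangulated category, by full triangulated subcategories $\T'$ and $\T''$ with $\Hom(\T'',\T')=0$. Let $\rho'$ and $\rho''$ be rank functions on $\T'$ and $\T''$. Then they have a common extension to a rank function $\rho$ on $\T$ such that, for every $\gamma:X\to Y$ with $X\in\T'$ and $Y\in\T''$,
\begin{equation}\label{eq:inner}
\rho(\gamma)=\inf\big\{\rho'(X)-\rho'(g)+\rho''(Y)-\rho''(e)\big\}.
\end{equation}
The infimum is taken over all $g:W\to X$ in $\T'$ and $e:Y\to V$ in $\T''$ with $e\gamma g=0$. If $\rho'$ and $\rho''$ are integral, then so is $\rho$.
\end{theorem}
\begin{proof}
Every $Z\in\T$ lies in a functorial exact triangle
\[
X_Z\xrightarrow{\gamma_Z}Y_Z\to Z\rightsquigarrow,\qquad X_Z\in\T',\quad Y_Z\in\T'',
\]
and the projections $Z\mapsto\Sigma X_Z$ and $Z\mapsto Y_Z$ are exact. Let $\E$ be the category of triples $(M',M'',\gamma)$, where $M'\in\Ab(\T')$, $M''\in\Ab(\T'')$ and $\gamma$ is a morphism from the image of $M'$ to the image of $M''$ in $\Ab(\T)$. Since both functors to $\Ab(\T)$ are exact, $\E$ is abelian, with kernels and cokernels computed componentwise. Hence
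\[
h:\T\to\E,\qquad h(Z)=(X_Z,Y_Z,\gamma_Z),
\]
is a homological functor. It commutes with $\Sigma$. The subobjects of $h(Z)$ are exactly the pairs $(\im g,\ker e)$ with $e\gamma_Zg=0$.

For $E=(M',M'',\gamma)$ put
\[
\theta(E)=\rho'(M')-\rho''(M''),\qquad\delta(E)=\sup_{S\subseteq E}\theta(S).
\]
Here $\theta$ is a weight of the kind used in King's stability \cite{King}. Both functions are $\Sigma$-invariant, $\theta$ is additive, and $\max(0,\theta(E))\leq\delta(E)\leq\rho'(M')$. For an exact sequence $0\to E_1\to E_2\to E_3\to0$ we have
\begin{equation}\label{eq:delta}
\delta(E_1)\leq\delta(E_2),\qquad\theta(E_1)+\delta(E_3)\leq\delta(E_2),\qquad\delta(E_2)\leq\delta(E_1)+\delta(E_3).
\end{equation}
The first inequality is clear. The second follows by taking preimages of subobjects of $E_3$. The third follows by intersecting a subobject of $E_2$ with $E_1$ and projecting it to $E_3$. It follows also that $\delta$ is additive on direct sums.

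Define
\[
\rho(Z)=2\delta(hZ)-\theta(hZ).
\]
This function is nonnegative, additive and $\Sigma$-invariant. Consider an exact triangle $Z_1\to Z_2\to Z_3\rightsquigarrow$ and write $\delta_i=\delta(hZ_i)$ and $\theta_i=\theta(hZ_i)$. Its long exact sequence breaks into short exact sequences
\[
0\to J_{i-1}\to hZ_i\to J_i\to0\quad(i=1,2,3),\qquad J_3\cong\Sigma J_0.
\]
Thus $\theta_1+\theta_3-\theta_2=2\theta(J_0)$, while \eqref{eq:delta} gives
\[
\delta_2\leq\delta(J_1)+\delta(J_2)\leq\big(\delta_1-\theta(J_0)\big)+\delta_3.
\]
Therefore
\[
\rho(Z_1)+\rho(Z_3)-\rho(Z_2)=2\big(\delta_1+\delta_3-\delta_2-\theta(J_0)\big)\geq0,
\]
and $\rho$ is a rank function. The left-hand side is twice the rank of the connecting morphism, which proves the claim about integrality.

If $Z\in\T'$ then $\delta(hZ)=\theta(hZ)=\rho'(Z)$. If $Z\in\T''$ then $\delta(hZ)=0$ and $\theta(hZ)=-\rho''(Z)$. So $\rho$ extends $\rho'$ and $\rho''$. Finally, for $Z=\cone(\gamma)$ we have $hZ\cong(X,Y,\gamma)$, and \eqref{eq:cone} gives $\rho(\gamma)=\rho'(X)-\delta(hZ)$. This is \eqref{eq:inner}.
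\end{proof}

\subsection{Joins and amalgamation}
Let $(\C',\rho')$ and $(\C'',\rho'')$ be ranked categories. Let $\Gamma(X,Y)$ be a dg bimodule, contravariant in $X\in\C'$ and covariant in $Y\in\C''$. Form the disjoint union of $\C'$ and $\C''$, adjoin $\Gamma(X,Y)$ as the complex of morphisms from $X$ to $Y$, and let $\G$ be the pretriangulated hull of the resulting dg category; compare \cite{KL}. Theorem \ref{thm:gluing} provides a rank function $\rho$ on $\G$.

\begin{defi}
The \emph{join} of $\C'$ and $\C''$ along $\Gamma$ is the dg quotient $\G/\Ker\rho$, with the induced object-faithful rank function. The canonical rank-preserving functors from $\C'$ and $\C''$ to it are denoted by $j'$ and $j''$.
\end{defi}

\begin{lem}\label{lem:full}
Let $\gamma\in H_0\Gamma(X,Y)$, where $\rho'(X)=\rho''(Y)=r$. Suppose that $e\gamma g=0$ implies $\rho'(g)+\rho''(e)\leq r$. Then $\gamma:j'X\to j''Y$ is an isomorphism in the join.
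\end{lem}
\begin{proof}
By \eqref{eq:inner} we have $\rho(\gamma)\geq r$, so $\rho(\cone\gamma)=0$ by \eqref{eq:cone}.
\end{proof}

The first application will give all our uniqueness statements.

\begin{theorem}\label{thm:amalgam}
Let $F':\C\to\C'$ and $F'':\C\to\C''$ be rank-preserving functors of ranked categories. Then there is a join of $\C'$ and $\C''$ in which $j'F'\cong j''F''$.
\end{theorem}
\begin{proof}
We may assume that the three categories are cofibrant and that $F'$ and $F''$ are dg functors. Using the bar construction, put
\[
\Gamma(W,V)=\C''(F''-,V)\otimes_{\C}\C'(W,F'-).
\]
The bimodule map $\C\simeq\C\otimes_\C\C\to\Gamma(F'-,F''-)$ defines a morphism of functors $\eta:j'F'\to j''F''$ with $\eta_X=\id\otimes\id$. We must show that every $\eta_X$ is invertible.

Suppose that $e\eta_Xg=e\otimes g$ vanishes, where $g:W\to F'X$ and $e:F''X\to V$. A semifree resolution of the $\C$-module $\C''(F''-,V)$ is a directed union of finite cell modules. Each of these is quasi-isomorphic to a representable module, because $\C$ is pretriangulated. The class $e$ comes from one of them, and $e\otimes g$ vanishes already in a sufficiently large one, say $\C(-,X_1)$. This gives morphisms $a:X\to X_1$ and $e_1:F''X_1\to V$ with
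\[
e=e_1F''(a),\qquad F'(a)g=0.
\]
Writing $\rho$ for the rank function of $\C$, we obtain $\rho''(e)\leq\rho(a)$, and $\rho'(g)\leq\rho(X)-\rho(a)$ by \eqref{eq:nullity}. Lemma \ref{lem:full} applies.
\end{proof}

\section{Reduced rank functions}\label{s:reduced}
A \emph{finite complex} is a bounded complex of finitely generated free $\kk$-modules. For such a complex $P$, let $b_P(\pp)$ be the total dimension of $H(P\otimes\kappa(\pp))$. If $X$ is an object of a pretriangulated dg category $\C$, then $X\otimes P$ is again an object of $\C$. This operation is exact in each variable and is preserved by functors.

A map $u:P\to Q$ of finite complexes is \emph{nil} if $u\otimes\kappa(\pp)$ is zero on homology for every prime $\pp$. In that case $b_{\cone u}=b_P+b_Q$. By Thomason's nilpotence theorem \cite[Theorem 3.6]{Tho}, some tensor power of a nil map is null-homotopic.

\begin{defi}\label{def:reduced}
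A rank function $\rho$ on $\C$ is
\begin{itemize}
\item \emph{reduced} if $\rho(X\otimes u)=0$ for all objects $X$ and all nil maps $u$;
\item \emph{concentrated at $\pp$} if $\rho(X\otimes P)=b_P(\pp)\rho(X)$ for all objects $X$ and all finite complexes $P$.
\end{itemize}
\end{defi}

The second property implies the first by \eqref{eq:cone}, and both are inherited by pullbacks. If $\kk$ is a field, every rank function has both. In checking that $\rho$ is reduced we may assume that $u$ has source $\kk$. Indeed, for $u:P\to Q$ the morphism $X\otimes u$ factors through $(X\otimes P)\otimes u^\sharp$, where $u^\sharp:\kk\to P^\vee\otimes Q$ is the nil map adjoint to $u$.

\begin{lem}\label{lem:vanish}
Let $f:X\to Y$ be a morphism of $\C$, and let $f_\pp$ be its image in $H_0(\C(X,Y)\otimes\kappa(\pp))$.
\begin{enumerate}
\item If $\rho$ is reduced and $f_\pp=0$ for all $\pp$, then $\rho(f)=0$.
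\item If $\rho$ is concentrated at $\pp$ and $f_\pp=0$, then $\rho(f)=0$.
\end{enumerate}
\end{lem}
\begin{proof}
Write a semifree resolution of $\C(X,Y)$ as a directed union of finite complexes $P_i$, all containing a cycle that represents $f$. This cycle is a map $u_i:\kk\to P_i$, and by adjunction $f$ factors through $X\otimes u_i$. The set $U_i$ of primes at which $u_i$ vanishes on homology is defined by an equality of ranks of matrices, so it is constructible. These sets increase with $i$, and their union is $\{\pp:f_\pp=0\}$.

In case (1), compactness of the constructible topology gives $U_i=\Spec\kk$ for some $i$, so $u_i$ is nil. In case (2), choose $i$ with $\pp\in U_i$. Then $b_{\cone u_i}(\pp)=b_{P_i}(\pp)+1$, and $\rho(X\otimes u_i)=0$ by \eqref{eq:cone}.
\end{proof}

\subsection{Decomposition over the ground ring}
Call a $\kk$-linear abelian category \emph{$\kk$-split} if $\ker a=\ker a^2$ and $\im a=\im a^2$ on each of its objects, for every $a\in\kk$.

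\begin{lem}\label{lem:split}
Let $\rho$ be a rank function on a $\kk$-linear triangulated category and let $a\in\kk$. If $\rho(a\cdot\id_X)=\rho(a^2\cdot\id_X)$ for all $X$, then $\ker a=\ker a^2$ and $\im a=\im a^2$ on every object of $\A_\rho$. A reduced rank function satisfies this hypothesis for every $a$, so in that case $\A_\rho$ is $\kk$-split.
\end{lem}
\begin{proof}
On $X$, the nested kernels of $a$ and $a^2$ have equal ranks, so they coincide in $\A_\rho$. This equality passes to subobjects of $X$, hence to every $M\in\A_\rho$. Then $a^2M\subseteq aM$ have equal ranks and coincide too.

Multiplication by $a$ on $\cone(a^2:\kk\to\kk)$ is nil. If $\rho$ is reduced, then $a$ annihilates $\Sigma^{-1}X\otimes\cone(a^2)$ in $\A_\rho$. This object surjects onto the kernel of $a^2$ on $X$, so $a$ and $a^2$ have the same kernel on $X$.
\end{proof}

Let $F\subseteq\kk$ be a finite set. An object $M$ of a $\kk$-split category equals $\ker a\oplus\im a$ for every $a$. It therefore has a natural decomposition $M=\bigoplus_{I\subseteq F}M_I$, where the elements of $I$ act on $M_I$ by zero and those of $F\setminus I$ act invertibly. If $I$ is not of the form $F\cap\qq$ for a prime $\qq$, then a power of the product of the elements of $F\setminus I$ lies in the ideal $(I)$, and so $M_I=0$. We discard these subsets. For each remaining $I$ we choose a prime $\qq_I$ with $F\cap\qq_I=I$; the choice is arbitrary.

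\begin{lem}\label{lem:filtration}
Let $P$ be a finite complex. Every sufficiently large finite set $F\subseteq\kk$ has the following property. Let $h$ be a $\kk$-linear homological functor from a pretriangulated dg category to a $\kk$-split category, such that $h(X\otimes u)=0$ for all $X$ and all nil $u$. Then $h(X\otimes P)_I$ has a filtration with $b_P(\qq_I)$ successive quotients, each of the form $h(\Sigma^iX)_I$.
\end{lem}
\begin{proof}
For a prime $\pp$, the localization $P_\pp$ is homotopy equivalent to a minimal complex. Clearing denominators, we find a finite complex $P'$ whose differential has entries $a_1,\dots,a_m\in\pp$, and a map $w:P'\to P$ which is a homotopy equivalence at $\pp$. Some $s\notin\pp$ then annihilates $\cone(w)$ up to homotopy. The set $D(s)\cap V(a_1,\dots,a_m)$ is constructible and contains $\pp$, and on it $b_P$ equals the total rank of $P'$. Finitely many such sets cover $\Spec\kk$. Let $F$ contain all the elements $s$ and $a_l$ that define them.

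Fix $I$, write $h_I=h(-)_I$, and take one of these sets containing $\qq_I$. Then $s$ acts invertibly on the values of $h_I$, and the $a_l$ act by zero. The first fact gives $h_I(X\otimes P)\cong h_I(X\otimes P')$. The second shows that $h_I(Y)\to h_I(Y\otimes Q)$ is injective for all $Y$, where $Q=\bigotimes_l\cone(a_l)$ is the Koszul complex.

Build $P'$ by attaching one basis element at a time, along maps $v:\Sigma^i\kk\to P''$ with entries among the $a_l$. Each $v\otimes Q$ is nil: the map $v$ vanishes at the primes containing all the $a_l$, and $Q$ is acyclic at the other primes. Hence $h_I(X\otimes v\otimes Q)=0$, and so $h_I(X\otimes v)=0$ for all $X$ by the injectivity above. Each attachment thus gives a short exact sequence
\[
0\to h_I(X\otimes P'')\to h_I(X\otimes\cone v)\to h_I(\Sigma^{i+1}X)\to0.\qedhere
\]
\end{proof}

If $\rho$ is reduced, the lemma applies to the functor $\C\to\A_\rho$. The functions $\rho_I(M)=\rho(M_I)$ are rank functions, and for $F$ large we obtain
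\begin{equation}\label{eq:integral}
\rho(f\otimes P)=\sum_Ib_P(\qq_I)\rho_I(f).
\end{equation}
This holds for identity morphisms by the lemma, and then for all $f$ by \eqref{eq:cone}.

\begin{prop}\label{prop:criteria}
Let $\rho$ be a rank function on $\C$.
\begin{enumerate}
\item It is concentrated at $\pp$ if and only if it is reduced and, for all $X$,
\begin{equation}\label{eq:char}
\rho(a\cdot\id_X)=0\ \text{ for }a\in\pp,\qquad\rho(a\cdot\id_X)=\rho(X)\ \text{ for }a\notin\pp.
\end{equation}
\item For $\kk=\Z$, it is reduced if and only if $\rho(p\cdot\id_X)=\rho(p^2\cdot\id_X)$ for all prime numbers $p$ and all $X$. In particular, it is concentrated at $\pp$ if and only if \eqref{eq:char} holds.
\end{enumerate}
\end{prop}
\begin{proof}
(1) For necessity take $P=\cone(a)$. Conversely, under \eqref{eq:char} only $I=F\cap\pp$ contributes to \eqref{eq:integral}, and we may take $\qq_I=\pp$.

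(2) Necessity is part of Lemma \ref{lem:split}. Conversely, a nil map $u:\Z\to P$ is a torsion element of $H_0(P)$ divisible by every prime. Let $r$ be the product of the primes dividing its order. Then $u=rv$, with $r^Nv=0$ for some $N\geq1$. Let $M$ be the image of $X\otimes v$ in $\A_\rho$. Lemma \ref{lem:split} gives $rM=r^NM=0$, that is, $\rho(X\otimes u)=0$.
\end{proof}

\subsection{Joins of reduced rank functions}
The next result allows us to iterate the formation of joins.

\begin{prop}\label{prop:persist}
If $\rho'$ and $\rho''$ are both reduced, both concentrated at $\pp$, or both integral, then the rank function on any join of $(\C',\rho')$ and $(\C'',\rho'')$ has the same property.
\end{prop}
\begin{proof}
It suffices to treat the rank function $\rho$ on $\G$, and integrality is part of Theorem \ref{thm:gluing}. Assume that $\rho'$ and $\rho''$ are reduced, and use the notation of the proof of that theorem.

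Let $\overline\E$ be the Serre quotient of $\E$ by the triples whose two components have rank zero. The functions $\theta$ and $\delta$ descend to $\overline\E$, since subobjects in a Serre quotient lift. The component functors from $\overline\E$ to $\A_{\rho'}$ and $\A_{\rho''}$ are exact and jointly detect zero objects, so $\overline\E$ is $\kk$-split. Moreover $X_{Z\otimes P}=X_Z\otimes P$ and $Y_{Z\otimes P}=Y_Z\otimes P$, naturally in $P$. Hence $h:\G\to\overline\E$ satisfies the hypothesis of Lemma \ref{lem:filtration}.

Fix $Z$ and $P$, take $F$ large, and write $E=hZ$ and $b_I=b_P(\qq_I)$. Lemma \ref{lem:filtration} and \eqref{eq:delta} give
\[
\theta(h(Z\otimes P))=\sum_Ib_I\theta(E_I),\qquad\delta(h(Z\otimes P))\leq\sum_Ib_I\delta(E_I).
\]
We claim that the inequality is an equality. Given $\varepsilon>0$, choose a subobject $S=(\im g,\ker e)$ of $E$ with $\theta(S)>\delta(E)-\varepsilon$. Since $\delta(E)=\sum_I\delta(E_I)$ and $\theta(S_I)\leq\delta(E_I)$, we have $\theta(S_I)>\delta(E_I)-\varepsilon$ for each $I$. The pair $(\im(g\otimes P),\ker(e\otimes P))$ is a subobject of $h(Z\otimes P)$. By \eqref{eq:integral}, the value of $\theta$ on it is
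\[
\sum_Ib_I\big(\rho'_I(g)-\rho''_I(Y_Z)+\rho''_I(e)\big)=\sum_Ib_I\theta(S_I).
\]
Letting $\varepsilon\to0$ proves the claim. Consequently
\[
\rho(Z\otimes P)=\sum_Ib_P(\qq_I)\big(2\delta(E_I)-\theta(E_I)\big).
\]

For a nil map $u:P\to Q$, apply this formula to $P$, $Q$ and $\cone(u)$ with one and the same $F$. Since $b_{\cone u}=b_P+b_Q$, we get $\rho(Z\otimes u)=0$. If $\rho'$ and $\rho''$ are concentrated at $\pp$, then $E=E_I$ for $I=F\cap\pp$, and the formula reads $\rho(Z\otimes P)=b_P(\pp)\rho(Z)$.
\end{proof}

\section{Rank functions and regular rings}\label{s:regular}
\begin{defi}
A morphism $f$ is \emph{split} if $fsf=f$ for some $s$. A triangulated or pretriangulated category is \emph{regular} if all its morphisms are split. A dg algebra $B$ is \emph{regular} if every homogeneous $b\in H(B)$ satisfies $bsb=b$ for some homogeneous $s$.
\end{defi}

If $B$ is regular, then so is $\Perf(B)$. Indeed, homogeneous matrices over $H(B)$ are split, as for ordinary regular rings. So the summands of finite sums of shifts of $B$ form a regular subcategory. It is closed under cones and therefore equals $\Perf(B)$.

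\begin{prop}\label{prop:necessary}
Every rank function on a regular pretriangulated dg category is reduced.
\end{prop}
\begin{proof}
Let $u:\kk\to P$ be nil, and put $v_n=X\otimes u^{\otimes n}:X\to X\otimes P^{\otimes n}$. Choose $s$ with $v_1sv_1=v_1$. For $n\geq1$, naturality gives
\[
(s\otimes P^{\otimes n})v_{n+1}=(sv_1\otimes P^{\otimes n})v_n=v_nsv_1=v_n,
\]
where the last equality holds because $v_n$ factors through $v_1$. Since $v_n=0$ for large $n$, descending induction yields $v_1=0$.
\end{proof}

\begin{theorem}\label{thm:regularcat}
Let $(\C,\rho)$ be a ranked category with $\rho$ reduced. Then there is a rank-preserving functor from $\C$ to a regular ranked category $\C_\infty$ whose rank function is morphism-faithful. If $\rho$ is integral, then so is the rank function of $\C_\infty$.
\end{theorem}
\begin{proof}
We may assume that $\C$ is cofibrant. For each prime $\pp$ define a dg functor from $\C$ to complexes of $\kappa(\pp)$-vector spaces by
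\[
M_\pp(X)=\bigoplus_{W\in\C}\C(W,X)\otimes\kappa(\pp).
\]
Let $\C_1$ be the join of two copies of $\C$ along the bimodule
\[
\Gamma(X,Y)=\prod_\pp\Hom_{\kappa(\pp)}(M_\pp X,M_\pp Y).
\]
An element of $H_0\Gamma(X,Y)$ is a family of maps of graded vector spaces $H(M_\pp X)\to H(M_\pp Y)$. The identity maps give elements $\eta_X\in H_0\Gamma(X,X)$, which form a natural transformation $j'\to j''$.

Suppose that $e\eta_Xg=0$, where $g:W\to X$ and $e:X\to V$. Evaluating on the classes $\id_W\otimes1$ shows that $(eg)_\pp=0$ for all $\pp$. Then $\rho(eg)=0$ by Lemma \ref{lem:vanish}, and $\rho(g)+\rho(e)\leq\rho(X)$ by \eqref{eq:nullity}. By Lemma \ref{lem:full}, $\eta_X$ is invertible in $\C_1$.

Now let $f:X\to Y$ be any morphism of $\C$. Maps of graded vector spaces are split, so there is $s\in H_0\Gamma(Y,X)$ with $fsf=f\eta_X$ in $H_0\Gamma(X,Y)$. In $\C_1$ this reads $j''(f)\,s\,j'(f)=j''(f)\eta_X$. Since $\eta_Y^{-1}j''(f)=j'(f)\eta_X^{-1}$, we get
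\[
j''(f)\,(s\eta_Y^{-1})\,j''(f)=j''(f).
\]
Thus $j'':\C\to\C_1$ makes every morphism split.

It also annihilates the morphisms of rank zero. Indeed, if $\rho(f)=0$, then the idempotent $\pi=s\eta_Y^{-1}j''(f)$ has rank zero. Hence $1-\pi$ has rank $\rho(X)$ and its cone has rank zero. The rank function of $\C_1$ is object-faithful, so $1-\pi$ is invertible. Therefore $\pi=0$ and $j''(f)=j''(f)\pi=0$.

By Proposition \ref{prop:persist}, the rank function of $\C_1$ is reduced, and is integral if $\rho$ is. We can therefore repeat the construction. Taking cofibrant replacements, we obtain rank-preserving dg functors $\C\to\C_1\to\C_2\to\cdots$. Let $\C_\infty$ be their colimit. It is pretriangulated, and every morphism and, up to isomorphism, every exact triangle of $\C_\infty$ comes from some $\C_n$. So $\C_\infty$ inherits a rank function. A morphism coming from $\C_n$ is split in $\C_{n+1}$, and is zero there if its rank is zero.
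\end{proof}

\begin{theorem}\label{thm:regular}
Let $A$ be a dg algebra and $\rho$ a rank function on $\Perf(A)$. The following are equivalent:
\begin{enumerate}
\item $\rho$ is reduced;
\item there are a map $f:A\to B$ to a regular dg algebra and a rank function $\sigma$ on $\Perf(B)$ whose pullback along $f$ is $\rho$.
\end{enumerate}
In particular, (2) always holds if $\kk$ is a field. Any two triples $(B,f,\sigma)$ as in (2) admit rank-preserving maps to a third one, compatible with the maps from $A$.
\end{theorem}
\begin{proof}
Proposition \ref{prop:necessary} shows that (2) implies (1). Conversely, take $\Phi:\Perf(A)\to\C_\infty$ as in Theorem \ref{thm:regularcat}, and let $B=\C_\infty(\Phi A,\Phi A)$. This dg algebra is regular. The functor $\Phi$ lands in the thick subcategory generated by $\Phi A$, whose idempotent completion is $\Perf(B)$. Extending the rank function to this completion gives $\sigma$, and $\Phi$ gives $f$.

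Given two triples $(B,f,\sigma)$ and $(B',f',\sigma')$, join $\Perf(B)$ and $\Perf(B')$ as in Theorem \ref{thm:amalgam}. The join is reduced by Propositions \ref{prop:necessary} and \ref{prop:persist}. Apply Theorem \ref{thm:regularcat} to it and take the endomorphism algebra of the common image of $A$.
\end{proof}

\subsection{Sylvester rank functions on ordinary rings}
We regard a Sylvester rank function $\rk$ on a ring $R$ as a function on maps between finitely generated projective modules, with $\rk(\id_R)=1$. By \cite[Proposition 3.9]{CL}, specialized at $q=1$, it extends to a rank function $\rho$ on $\Perf(R)$ given on a bounded complex $X$ of such modules by
\begin{equation}\label{eq:derived}
\rho(X)=\sum_n\big(\rk(\id_{X_n})-\rk(d_n)-\rk(d_{n+1})\big).
\end{equation}
In the other direction, an object of rank $1$ in a triangulated category defines a Sylvester rank function on its endomorphism ring, since matrices over that ring are morphisms \cite[Proposition 2.12]{CL}.

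\begin{theorem}\label{thm:sylvester}
A Sylvester rank function $\rk$ on a ring $R$ is pulled back from a von Neumann regular ring $U$ if and only if $\rk(p)=\rk(p^2)$ for every prime number $p$. If $R$ is an algebra over a field, then every Sylvester rank function on $R$ is of this form, with $R\to U$ a homomorphism of algebras over that field.
\end{theorem}
\begin{proof}
In a regular ring $p=psp=p^2s$ for some $s$, so the condition is necessary.

Let $\rho$ be given by \eqref{eq:derived}. If $\rho$ is reduced over $\kk$, then Theorem \ref{thm:regular} gives a map $R\to B$, and $U=H_0(B)$ is the required ring. This settles the case of an algebra over a field. In general take $\kk=\Z$; it remains to verify the criterion of Proposition \ref{prop:criteria}(2).

The terms $X_n$ of a complex $X$ are objects of $\Perf(R)$, so they form a complex $X_\bullet$ in the abelian category $\A_\rho$. Formula \eqref{eq:derived} says that $\rho(X)$ is the total rank of the homology of $X_\bullet$. Since $\rk(p)=\rk(p^2)$, the endomorphisms $p$ and $p^2$ of $R$ have the same kernel and the same image in $\A_\rho$. The same then holds for each $X_n$. Hence $X_\bullet$ is the direct sum of a complex on which $p$ is zero and one on which $p$ is invertible. The mapping cones of $p$ and $p^2$ on $X_\bullet$ therefore have isomorphic homology, and $\rho(p\cdot\id_X)=\rho(p^2\cdot\id_X)$ by \eqref{eq:cone}.
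\end{proof}

\begin{cor}
Let $R\to R'$ and $R\to R''$ be ring homomorphisms. Sylvester rank functions on $R'$ and $R''$ with the same pullback to $R$ have a common extension to the ring coproduct $R'*_RR''$.
\end{cor}
\begin{proof}
By \eqref{eq:derived}, the associated rank functions on $\Perf(R')$ and $\Perf(R'')$ have the same pullback to $\Perf(R)$. Apply Theorem \ref{thm:amalgam}. The coproduct maps to the endomorphism ring of the common image of $R$ in the join, and this object has rank $1$.
\end{proof}

\section{Integral rank functions and dg skew-fields}\label{s:simple}
To pass from regular targets to simple ones, we first decompose every object into copies of a single object of rank one. This takes one more join.

\begin{theorem}\label{thm:simplecat}
A rank function $\rho$ on a pretriangulated dg category $\C$ is the pullback of $\dim$ along a functor $\C\to\Perf(K)$, for some dg skew-field $K$, if and only if it is integral and concentrated at a prime of $\kk$.
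\end{theorem}
\begin{proof}
The rank function $\dim$ is integral, and it is reduced by Proposition \ref{prop:necessary}. It satisfies \eqref{eq:char} for $\pp=\ker(\kk\to H_0K)$, so it is concentrated at $\pp$. This proves necessity.

Conversely, let $\rho$ be integral and concentrated at $\pp$, put $\kappa=\kappa(\pp)$, and assume that $\C$ is cofibrant. Let $\C''$ be the dg category of bounded complexes of finite-dimensional $\kappa$-vector spaces. Its rank function $\dim$ is integral and concentrated at $\pp$. Join $\C$ and $\C''$ along
\[
\Gamma(W,V)=\bigoplus_{X\in\C}\ \bigoplus_{i=1}^{\rho(X)}\C(W,X)\otimes V.
\]
For $X\in\C$ of rank $r$, let $\gamma_X:X\to\kappa^r$ have as its $i$-th component the element $\id_X\otimes1$ of the summand indexed by $(X,i)$.

Take $g:W\to X$ and $e=(e_1,\dots,e_r):\kappa^r\to V$. The component of $e\gamma_Xg$ in the summand $(X,i)$ is
\[
g_\pp\otimes e_i\in H(\C(W,X)\otimes\kappa)\otimes_\kappa H(V).
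\]
So $e\gamma_Xg=0$ forces $e=0$ or $g_\pp=0$, and in the latter case $\rho(g)=0$ by Lemma \ref{lem:vanish}. In both cases $\rho(g)+\dim(e)\leq r$. By Lemma \ref{lem:full}, $X$ is isomorphic to $\kappa^r$ in the join.

The join is integral and reduced by Proposition \ref{prop:persist}. Map it to a category $\C_\infty$ as in Theorem \ref{thm:regularcat}, and let $S$ be the image of $\kappa$, an object of rank $1$. The rank function of $\C_\infty$ is integral and morphism-faithful. Hence a nonzero morphism $\Sigma^iS\to S$ has rank $1$, its cone has rank $0$, and it is invertible. Thus $K=\C_\infty(S,S)$ is a dg skew-field. The pretriangulated subcategory generated by $S$ is $\Perf(K)$, the rank function on it is $\dim$, and it contains the image of $\C$.
\end{proof}

Let $B$ be a simple Artinian dg algebra whose homology is an algebra of $n\times n$ matrices over a graded skew-field. All objects of $\Perf(B)$ are sums of shifts of one indecomposable object \cite[Proposition 2.25]{CL}. So $\Perf(B)$ has a unique rank function with value $1$ on $B$, and $n$ times this function is integral. For a map $f:A\to B$, let $\rho_f$ be its pullback to $\Perf(A)$.

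Following \cite{Sch}, we call two maps $A\to B$ and $A\to B'$ to simple Artinian dg algebras \emph{equivalent} if they become equal after composition with maps $B\to B''$ and $B'\to B''$ to a third one.

\begin{theorem}\label{thm:simple}
Let $A$ be a dg algebra. The assignment $f\mapsto\rho_f$ is a bijection between:
\begin{itemize}
\item equivalence classes of maps from $A$ to simple Artinian dg algebras;
\item rank functions $\rho$ on $\Perf(A)$ such that $\rho(A)=1$, the function $n\rho$ is integral for some integer $n\geq1$, and $\rho$ is concentrated at a prime of $\kk$.
\end{itemize}
The last condition is automatic if $\kk$ is a field, and amounts to \eqref{eq:char} if $\kk=\Z$. The class corresponding to $\rho$ contains a map to an algebra of $n\times n$ matrices over a dg skew-field if and only if $n\rho$ is integral. In particular, it contains a map to a dg skew-field if and only if $\rho$ is integral.
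\end{theorem}
\begin{proof}
As in the proof of Theorem \ref{thm:simplecat}, the normalized rank function of $\Perf(B)$ is concentrated at $\ker(\kk\to H_0B)$. So $\rho_f$ has the listed properties. Equivalent maps give the same function, by the uniqueness of the normalized rank function of $\Perf(B)$.

Let $\rho$ be as in the statement, with $n\rho$ integral. The proof of Theorem \ref{thm:simplecat}, applied to $n\rho$, gives a functor $\Perf(A)\to\Perf(K)$ taking $A$ to $K^n$. This is a map $f:A\to M_n(K)$ with $\rho_f=\rho$.

Finally, let $f:A\to B$ and $f':A\to B'$ satisfy $\rho_f=\rho_{f'}$. A nonzero rank function is concentrated at no more than one prime, by \eqref{eq:char}. So the normalized rank functions of $\Perf(B)$ and $\Perf(B')$ are concentrated at the same prime. Multiply both by a common integer to make them integral, and form the join of Theorem \ref{thm:amalgam}. By Proposition \ref{prop:persist} and Theorem \ref{thm:simplecat}, it has a rank-preserving functor to some $\Perf(K'')$. The common image of $A$ there is nonzero, so its dg endomorphism algebra $B''$ is simple Artinian. The resulting maps $B\to B''$ and $B'\to B''$ agree on $A$, because the two functors from $\Perf(A)$ are isomorphic. This also shows that equivalence is a transitive relation.
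\end{proof}

\begin{rem}
Over a field, Theorem \ref{thm:simplecat} applies to every prime rank function. The localizing ones are those realized by a finite homological epimorphism, by \cite[Theorem 6.5]{CL}. The maps constructed here need not be epimorphisms in any sense.
\end{rem}

\subsection{Two examples}
An integer-valued Sylvester rank function on a ring always comes from a skew-field. The literal derived analogue of this statement is false.

\begin{example}
Let $\kk=\Z$, and let $\C$ be the bounded derived category of finitely generated $\Z/p^2$-modules. It is generated by $\Z/p$, so $\C\simeq\Perf(A)$, where $A$ is the derived endomorphism algebra of $\Z/p$. The total length of homology is an integral rank function $\rho$ with $\rho(A)=1$, and $p=0$ in $H(A)$. However, on the object $\Z/p^2$ multiplication by $p$ has rank $1$, while multiplication by $p^2$ has rank $0$. So $\rho$ is not induced by any map to a regular dg algebra, and in particular not by a map to a dg skew-field.
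\end{example}

Over a general ground ring, Definition \ref{def:reduced} cannot be replaced with a condition on the elements of $\kk$.

\begin{example}
Let $\kk=\mathbb F[x]/(x^2)$ for a field $\mathbb F$, and define $\rho(X)=\dim_{\mathbb F}H(X\otimes\cone(x))$ on $\Perf(\kk)$. This integral rank function satisfies \eqref{eq:char} for $\pp=(x)$, because $x$ is null-homotopic on $\cone(x)$. We have $\rho(\kk)=2$. The complex $P=(\kk\xrightarrow{x}\kk\xrightarrow{x}\kk)$ has two-dimensional homology, so $\rho(P)\leq4$, whereas $b_P(\pp)\rho(\kk)=6$. By Proposition \ref{prop:criteria}(1), $\rho$ is not reduced.
\end{example}

\section{Triangulated categories without enhancement}\label{s:triangulated}
In this section $\kk=\Z$. A \emph{simple} triangulated category is one equivalent to $\Perf(K)$ for a graded skew-field $K$ \cite[Proposition 2.18]{CL}. It carries the rank function $\dim$. The homotopy category of perfect modules over a dg skew-field is simple \cite[Proposition 2.25]{CL}.

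\begin{theorem}\label{thm:triangulated}
Let $\rho$ be a nonzero rank function on a triangulated category $\T$.
\begin{enumerate}
\item It is pulled back along an exact functor to a regular triangulated category if and only if $\rho(p\cdot\id_X)=\rho(p^2\cdot\id_X)$ for all prime numbers $p$ and all $X$.
\item It is the pullback of $\dim$ along an exact functor to a simple triangulated category if and only if it is integral and satisfies \eqref{eq:char} for some prime ideal $\pp$ of $\Z$.
\item Any two functors as in (2) become isomorphic after composition with dimension-preserving exact functors to a third simple triangulated category.
\end{enumerate}
\end{theorem}
\begin{proof}
If $p\cdot\id_X$ is split, then it factors through $p^2\cdot\id_X$. In a simple category each integer acts either by zero or invertibly. So the conditions in (1) and (2) are necessary.

Regard $\T$ as a dg category with zero differential, whose morphisms of degree $n$ from $X$ to $Y$ are $\Hom(\Sigma^nX,Y)$. Let $\C$ be its pretriangulated hull. The inclusion $\T\to H_0(\C)$ is additive and commutes with $\Sigma$, although it need not be exact. Since $\T$ has shifts and finite sums, a twisted complex $Z\in\C$ is given by an object $X\in\T$ and a square-zero morphism $d:\Sigma^{-1}X\to X$.

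The restriction $\mathcal H(Z)$ of the functor $H_0\C(-,Z)$ to $\T$ is the homology of $\Sigma^{-1}X\to X\to\Sigma X$ in $\Ab(\T)$. The functor $\mathcal H:H_0(\C)\to\Ab(\T)$ is homological and commutes with $\Sigma$. Hence $\hat\rho(f)=\rho(\im\mathcal Hf)$ is a rank function on $\C$. It agrees with $\rho$ on the morphisms of $\T$, it is integral if $\rho$ is, and
\begin{equation}\label{eq:twisted}
\hat\rho(Z)=\rho(X)-2\rho(d).
\end{equation}

Under the hypothesis of (1), Lemma \ref{lem:split} gives $p\mathcal H(Z)=p^2\mathcal H(Z)$ in $\A_\rho$. So $\hat\rho$ is reduced by Proposition \ref{prop:criteria}. Under the hypothesis of (2), condition \eqref{eq:char} passes from the objects of $\T$ to their subobjects in $\A_\rho$, so $\hat\rho$ is concentrated at $\pp$. Theorem \ref{thm:regularcat} in the first case, and Theorem \ref{thm:simplecat} in the second, now give a rank-preserving functor $\Phi:\C\to\D$. In both cases $\D$ is regular with a morphism-faithful rank function, and in the second it is simple.

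We claim that the restriction of $\Phi$ to $\T$ is exact. The image of the long sequence of an exact triangle of $\T$ is a complex in $\Ab(H_0\D)$. Its homology has rank zero, because $\Phi$ preserves the ranks of all morphisms. By morphism-faithfulness the complex is exact. As $\D$ is regular, the kernels at the three vertices have complements, and these provide a contracting homotopy of the image triangle. Contractible triangles are exact \cite[Proposition 1.3.8]{Nee}. This proves (1) and (2).

For (3), let $F:\T\to\Perf(K)$ be an exact functor inducing $\rho$, where $K$ is a graded skew-field. View $K$ as a dg ring with zero differential. Then $F$ is a dg functor to graded $K$-vector spaces, and it extends to $\C$ by sending $(X,d)$ to the complex $(FX,Fd)$. The homology of this complex has dimension $\rho(X)-2\rho(d)$, so the extension induces $\hat\rho$ by \eqref{eq:twisted}. Given two such functors, apply Theorem \ref{thm:amalgam} to their extensions. Since $\rho\neq0$, both targets are concentrated at the same prime. By Proposition \ref{prop:persist} and Theorem \ref{thm:simplecat}, the join has a rank-preserving functor to the perfect modules over a dg skew-field. Passing to homotopy categories and restricting to $\T$ completes the proof.
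\end{proof}

\begin{thebibliography}{99}
\bibitem{AC} P. Ara and J. Claramunt, \emph{Sylvester matrix rank functions on crossed products}, arXiv:1902.06476.
\bibitem{CL} J. Chuang and A. Lazarev, \emph{Rank functions on triangulated categories}, J. Reine Angew. Math. 781 (2021); arXiv:2101.01248.
\bibitem{Cohn} P. M. Cohn, \emph{Skew fields: theory of general division rings}, Cambridge University Press, 1995.
\bibitem{CGMZ} T. Conde, M. Gorsky, F. Marks and A. Zvonareva, \emph{A functorial approach to rank functions on triangulated categories}, J. Reine Angew. Math. 811 (2024); arXiv:2209.00898.
\bibitem{CB} W. Crawley-Boevey, \emph{Additive functions on locally finitely presented Grothendieck categories}, Comm. Algebra 22 (1994).
\bibitem{Dri} V. Drinfeld, \emph{DG quotients of DG categories}, J. Algebra 272 (2004).
\bibitem{FR} M. Fortin and C. Reutenauer, \emph{Commutative/noncommutative rank of linear matrices and subspaces of matrices of low rank}, S\'em. Lothar. Combin. 52 (2004).
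\bibitem{Jai} A. Jaikin-Zapirain, \emph{$L^2$-Betti numbers and their analogues in positive characteristic}, in: Groups St Andrews 2017 in Birmingham, Cambridge University Press, 2019.
\bibitem{JL} A. Jaikin-Zapirain and D. L\'opez-\'Alvarez, \emph{On the space of Sylvester matrix rank functions}, arXiv:2012.15844.
\bibitem{Kel} B. Keller, \emph{On differential graded categories}, in: Proceedings of the ICM, Madrid 2006, Vol. II.
\bibitem{King} A. D. King, \emph{Moduli of representations of finite-dimensional algebras}, Quart. J. Math. Oxford 45 (1994).
\bibitem{KL} A. Kuznetsov and V. A. Lunts, \emph{Categorical resolutions of irrational singularities}, Int. Math. Res. Not. (2015); arXiv:1212.6170.
\bibitem{Lur} J. Lurie, \emph{Higher algebra}, 2017.
\bibitem{Mal} P. Malcolmson, \emph{Determining homomorphisms to skew fields}, J. Algebra 64 (1980).
\bibitem{Nee} A. Neeman, \emph{Triangulated categories}, Ann. of Math. Stud. 148, Princeton University Press, 2001.
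\bibitem{Sch} A. H. Schofield, \emph{Representations of rings over skew fields}, London Math. Soc. Lecture Note Ser. 92, Cambridge University Press, 1985.
\bibitem{She} D. Sheiham, \emph{Universal localization of triangular matrix rings}, Proc. Amer. Math. Soc. 134 (2006).
\bibitem{Tho} R. W. Thomason, \emph{The classification of triangulated subcategories}, Compositio Math. 105 (1997).
\bibitem{Toe} B. To\"en, \emph{The homotopy theory of dg-categories and derived Morita theory}, Invent. Math. 167 (2007).
\end{thebibliography}
\end{document}
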